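\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\red}[2]{\ell^{#1}\overline{H}{}^{#2}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Besov cochains and $\ell^p$-cohomology]{A Bourdon--Pajot-type description of $\ell^p$-cohomology in all degrees}
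\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Bourdon and Pajot identifies the first $\ell^p$-cohomology of a Gromov hyperbolic complex with a Besov space on its boundary. We extend this identification to every degree, replacing the Besov space by a Banach complex of Alexander--Spanier cochains. We also give vanishing and non-vanishing ranges in terms of the conformal dimension of the boundary. These imply the Singer and Hopf conjectures for closed aspherical triangulated manifolds of even dimension $n$ whose fundamental group is hyperbolic and has conformal dimension less than $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simplicial complex of bounded geometry, and let $p \in [1,\infty)$. The $p$-summable simplicial cochains on $X$ form a complex of Banach spaces. Its cohomology $\ell^pH^k(X)$ is the \emph{$\ell^p$-cohomology} of $X$, and dividing the cocycles by the closure of the coboundaries instead gives the \emph{reduced} space $\red{p}{k}(X)$. Among uniformly contractible complexes, both are quasi-isometry invariants; see \cite[Chapter 8]{Gromov-AI} and \cite{BP}.

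We call $X$ a \emph{hyperbolic complex} if it is moreover uniformly contractible, Gromov hyperbolic and visual, and has a uniformly perfect boundary $\partial X$. The main examples are the Rips complexes of non-elementary hyperbolic groups. The \emph{conformal gauge} of $\partial X$ consists of the metrics that are quasisymmetrically equivalent to a visual metric. It determines $X$ up to quasi-isometry, so it should be possible to compute the $\ell^p$-cohomology on the boundary. In degree one, this was achieved in \cite{BP}, following work of Pansu \cite{Pansu-deg1} on homogeneous spaces.

\begin{thm}[\textbf{Bourdon--Pajot}]\label{thm:BP}
Let $X$ be a hyperbolic complex, let $\rho$ be an Ahlfors $Q$-regular metric in the conformal gauge of $Z = \partial X$, and let $\mu$ be its Hausdorff $Q$-measure. Then $\ell^pH^1(X)$ is isomorphic to the space of functions $u \in L^p(Z)$ with
\[
	\int_{Z^2} \frac{\abs{u(z_1) - u(z_0)}^p}{\rho(z_0,z_1)^{2Q}} \, d\mu(z_0)\, d\mu(z_1) < \infty,
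\]
taken modulo constants.
\end{thm}

This result has been applied to conformal dimension, affine actions on $L^p$-spaces, and random walks; see e.g.\ \cite{Bourdon-Lp, BK, Nica, MT}. In higher degrees, the boundary descriptions known to us require a homogeneous structure. For real hyperbolic spaces and some other solvable Lie groups, classes can be represented by differential forms on the boundary with distributional coefficients; see \cite{Pansu-pinching, BR-nonvanishing}. The boundary of a general hyperbolic group has no smooth structure, and to our knowledge the problem of extending Theorem \ref{thm:BP} to degrees $k \ge 2$ has remained open.

In this paper, we solve this problem in every degree and for every $p \in [1,\infty)$. The role of differential forms is taken by functions of several boundary points.

\subsection{The main result}

Let $(Z,\rho)$ be a compact uniformly perfect metric space with a doubling measure $\mu$. For $z = (z_0, \dots, z_k) \in Z^{k+1}$, write $\diam z = \max_{i,j} \rho(z_i,z_j)$. If $k \ge 1$, a \emph{Besov $k$-cochain} is an alternating measurable function $F \colon Z^{k+1} \to \R$ with
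\begin{equation}\label{eq:besov}
	\norm{F}_{B^k_p}^p = \int_{Z^{k+1}} \frac{\abs{F(z)}^p}{\mu(B(z_0, \diam z))^{k+1}} \, d\mu^{k+1}(z) < \infty.
\end{equation}
We denote the resulting Banach space by $B^k_p = B^k_p(Z,\mu)$, and we set $B^0_p = 0$. In the Ahlfors $Q$-regular case, the denominator in \eqref{eq:besov} is comparable with $(\diam z)^{(k+1)Q}$. The Alexander--Spanier differential
\begin{equation}\label{eq:AS}
	dF(z_0, \dots, z_{k+1}) = \sum_{i=0}^{k+1} (-1)^i F(z_0, \dots, \hat{z_i}, \dots, z_{k+1})
\end{equation}
is a bounded map $B^k_p \to B^{k+1}_p$, as we check in Lemma \ref{lem:weight}.

\begin{thm}\label{thm:main}
Let $X$ be a hyperbolic complex, let $\rho$ be any metric in the conformal gauge of $Z = \partial X$, let $\mu$ be any doubling measure on $(Z,\rho)$, and let $p \in [1,\infty)$. Then the complex of $\ell^p$-cochains on $X$ is homotopy equivalent, through bounded linear maps, to
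\[
	0 \longrightarrow B^1_p(Z,\mu) \xrightarrow{\ d\ } B^2_p(Z,\mu) \xrightarrow{\ d\ } B^3_p(Z,\mu) \xrightarrow{\ d\ } \cdots.
\]
In particular, there are topological isomorphisms
\[
	\ell^pH^k(X) \cong H^k(B^*_p(Z,\mu)) \quad \text{and} \quad \red{p}{k}(X) \cong \overline{H}{}^k(B^*_p(Z,\mu))
\]
for every $k \ge 0$.
\end{thm}

A cocycle in $B^1_p$ has the form $u(z_1) - u(z_0)$, so the case $k = 1$ recovers Theorem \ref{thm:BP}. The proof also shows that, for any $(Z,\rho,\mu)$ as above, the cohomology of $B^*_p(Z,\mu)$ does not depend on $\mu$ and is a quasisymmetry invariant of $Z$. This is not evident from \eqref{eq:besov}, since two doubling measures can be mutually singular.

Alexander--Spanier cochains with $L^p$-norms have been studied in \cite{BSSS, Genton, HK}, mainly in order to compute the cohomology of the underlying space at a given scale. Measurable cochains on a boundary also compute bounded cohomology, by the work of Burger and Monod \cite{BM}. Our proof uses the double complex method of Weil \cite{Weil}, applied to functions of both interior and boundary points.

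\subsection{Lipschitz cochains and conformal dimension}

The simplest Besov cocycles come from functions. For real-valued functions $u_1, \dots, u_k$ on any set, we denote
\[
	[u_1, \dots, u_k](y_0, \dots, y_k) = \det \bigl( u_a(y_b) - u_a(y_0) \bigr)_{a,b=1}^k.
\]
This is a cocycle, which plays the part of $du_1 \wedge \dots \wedge du_k$. If $Z$ is Ahlfors $Q$-regular and the $u_a$ are Lipschitz, then it is $O((\diam z)^k)$, and so belongs to $B^k_p$ when $p > Q/k$. In this range, such cocycles account for all of the reduced cohomology.

\begin{thm}\label{thm:ranges}
Let $X$ be a hyperbolic complex, let $\rho$ be an Ahlfors $Q$-regular metric in the conformal gauge of $Z = \partial X$, and let $p \in [1,\infty)$.
\begin{enumerate}[label=(\roman*)]
	\item\label{it:vanish} If $k \ge 2$ and $p > Q/(k-1)$, then $\ell^pH^k(X) = 0$. If $k \ge 2$ and $p = Q/(k-1) > 1$, then $\red{p}{k}(X) = 0$.
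	\item\label{it:dense} If $k \ge 1$ and $p > Q/k$, then the classes of the cocycles $[u_1, \dots, u_k]$ with $u_a \colon Z \to \R$ Lipschitz span a dense subspace of $\red{p}{k}(X)$.
	\item\label{it:nonvanish} Suppose that $1 \le k < n$, $1 \le r \le p$, $p > Q/k$, and $1/r - 1/p < (n-k)/Q$. If $\red{r}{n}(X) \ne 0$, then $\red{p}{k}(X) \ne 0$.
\end{enumerate}
\end{thm}

Bourdon \cite{Bourdon-Lp} showed that $\ell^pH^k(X)$ vanishes for all $k \ge 2$ when $p$ is large. For pinched negatively curved manifolds, there are degree-dependent ranges in terms of the pinching constant, obtained by contracting forms along the geodesic flow; see \cite{Gromov-AI, Pansu-pinching}. Our proof of \ref{it:vanish} is a metric version of that argument. We have not found the threshold $Q/(k-1)$ in the literature in this generality; for related results on buildings, see \cite{LN}.

The infimum of the admissible exponents $Q$ is the \emph{(Ahlfors regular) conformal dimension} $\Cdim \partial X$. For $p = 2$, Theorem \ref{thm:ranges} bounds it from below in terms of the $L^2$-Betti numbers $b_k^{(2)}$.

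\begin{cor}\label{cor:groups}
Let $\Gamma$ be a non-elementary hyperbolic group. If $b_k^{(2)}(\Gamma) \ne 0$ for some $k \ge 2$, then $\Cdim \partial\Gamma \ge 2k-2$, and no metric in the conformal gauge is Ahlfors $(2k-2)$-regular. In particular, if $\Gamma$ acts convex cocompactly on a real or complex hyperbolic space of real dimension $N \ge 2$, then $b_k^{(2)}(\Gamma) = 0$ for all $k > N/2$.
\end{cor}

The last conclusion is the one predicted for these actions by the action dimension conjecture of Davis and Okun \cite{DO}.

\subsection{Aspherical manifolds}

Let $M$ be a closed aspherical manifold of dimension $n = 2m$. The \emph{Singer conjecture} asserts that the $L^2$-Betti numbers of the universal cover $\widetilde M$ vanish outside degree $m$. The \emph{Hopf conjecture} asserts that $(-1)^m \chi(M) > 0$ if $M$ is negatively curved. We refer to \cite[Chapter 11]{Luck} for background.

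Both statements are known for K\"ahler manifolds of negative curvature \cite{Gromov-Kahler}, and when the sectional curvature is pinched in a negative interval of relative length $O(1/n)$ \cite{DX, JX, BB}. Di Cerbo and Stern \cite{DS} obtain vanishing in low degrees from Ricci bounds, and the Singer conjecture in dimension four is proved in the recent preprint \cite{OpenAI}. Our condition involves only the quasi-isometry type of the fundamental group.

\begin{thm}\label{thm:manifolds}
Let $M$ be a closed aspherical triangulated manifold of dimension $n \ge 2$ whose fundamental group $\Gamma$ is hyperbolic, and let $Q = \Cdim \partial\Gamma$.
\begin{enumerate}[label=(\roman*)]
	\item\label{it:M1} If $1 \le k < n$, $p \ge 1$, and $k - (n - Q) < Q/p < k$, then $\red{p}{k}(\widetilde M) \ne 0$.
	\item\label{it:M2} If $n = 2m$ and $Q < n$, then $b_k^{(2)}(\widetilde M) = 0$ for $k \ne m$, and
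	\[
		(-1)^m \chi(M) = b_m^{(2)}(\widetilde M) > 0.
	\]
	\item\label{it:M3} If $n = 2m$ and the conformal gauge of $\partial\Gamma$ contains an Ahlfors $n$-regular metric, then $b_k^{(2)}(\widetilde M) = 0$ for $k \ne m$.
\end{enumerate}
\end{thm}

Real hyperbolic manifolds have $Q = n-1$. For them, part \ref{it:M1} gives non-vanishing whenever $k-1 < Q/p < k$, so the threshold in Theorem \ref{thm:ranges} \ref{it:vanish} is sharp in every degree. Complex hyperbolic manifolds fall under the endpoint case \ref{it:M3}.

\begin{cor}\label{cor:entropy}
Let $M$ be a closed aspherical smooth manifold of even dimension $n$. The conclusions of Theorem \ref{thm:manifolds} \ref{it:M2} hold in each of the following cases.
\begin{enumerate}[label=(\roman*)]
	\item $M$ has a Riemannian metric with sectional curvature at most $-1$ and volume entropy less than $n$.
	\item $\pi_1(M)$ is isomorphic to a convex cocompact group of isometries of the real hyperbolic space $\Hyp^{n+1}$.
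\end{enumerate}
\end{cor}

The first case requires no lower curvature bound, although it does not recover the best pinching constants of \cite{JX, BB}. We do not settle either conjecture in general: when $Q > n$, our method does not decide the degrees next to the middle one.

\section{Preliminaries}

The letter $C$ denotes a positive constant that may depend on $Z$, $\mu$, $p$, and the degrees of the cochains involved, and that may change from line to line. We write $C(R)$ if it also depends on a parameter $R$. Two quantities are \emph{comparable}, written $\approx$ or $\approx_R$, if their ratio is bounded above and below by such constants.

All of our cochain complexes consist of Fr\'echet spaces, and chain maps and homotopies are required to be continuous. A homotopy equivalence therefore induces topological isomorphisms on both reduced and unreduced cohomology.

\subsection{Hyperbolic complexes and their boundaries}

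A simplicial complex has \emph{bounded geometry} if the number of simplices containing a vertex is uniformly bounded; we give it the length metric with regular unit simplices. It is \emph{uniformly contractible} if every ball of radius $R$ is contractible inside the concentric ball of some radius $R'(R)$. A hyperbolic space is \emph{visual} if all of its points lie within a bounded distance of geodesic rays from a base point. For quasisymmetric maps, doubling measures, and uniformly perfect spaces, see \cite{Heinonen}.

From now on, $(Z,\rho)$ is a compact uniformly perfect space, normalized so that $\diam Z = 1/2$, and $\mu$ is a doubling measure on $Z$. By \cite[Chapter 13]{Heinonen}, there is a $\gamma > 0$ such that
\begin{equation}\label{eq:reverse}
	\mu(B(z,r)) \le C (r/r')^\gamma \mu(B(z,r')) \qquad \text{for } 0 < r \le r' \le 1.
\end{equation}
In particular, $\mu$ has no atoms.

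\subsection{The hyperbolic filling}

For $n \ge 0$, choose a maximal subset $Z_n \subset Z$ whose points are at mutual distance at least $2^{-n}$. Let $V_n = Z_n \times \{n\}$ and $V = \bigcup_n V_n$. For $v = (x,n) \in V$, we write
\[
	x_v = x, \qquad \abs{v} = n, \qquad B_v = B(x, 2^{1-n}).
\]
The set $V_0$ consists of a single point $o$. We join distinct $v, w \in V$ by an edge if $\bigl\lvert \abs{v} - \abs{w} \bigr\rvert \le 1$ and $B_v \cap B_w \ne \emptyset$. This gives a connected graph of bounded degree, called the \emph{hyperbolic filling} of $Z$. We denote its graph metric by $\dist$.

Fix Borel maps $\pi_n \colon Z \to V_n$ with $\rho(z, x_{\pi_n(z)}) < 2^{-n}$. We use the following two facts throughout.
\begin{enumerate}[label=(F\arabic*)]
	\item\label{F1} If $\dist(v,w) \le R$, then $\bigl\lvert \abs{v} - \abs{w} \bigr\rvert \le R$, $\rho(x_v,x_w) \le C(R) 2^{-\abs{v}}$, and $\mu(B_v) \approx_R \mu(B_w)$.
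	\item\label{F2} If $\bigl\lvert \abs{v} - \abs{w} \bigr\rvert \le R$ and $\rho(x_v,x_w) \le R 2^{-\abs{v}}$, then $\dist(v,w) \le C(R)$.
\end{enumerate}
The first is immediate. For the second, follow the paths $\pi_n(x_v)$ and $\pi_n(x_w)$ from $v$ and $w$ towards $o$. They are equal or adjacent as soon as $2^{-n} \ge \rho(x_v,x_w)$.

The relevance of the filling is the following result, for which we refer to \cite[Section 2]{BP} and \cite[Chapters 6--7]{BS}.

\begin{prop}\label{prop:filling}
If $X$ is a hyperbolic complex and $\rho$ is in the conformal gauge of $Z = \partial X$, then $(Z,\rho)$ is doubling and uniformly perfect, and $X$ is quasi-isometric to $V$. Moreover, quasisymmetrically equivalent compact, doubling, uniformly perfect spaces have quasi-isometric fillings.
\end{prop}

\subsection{Chains and cochains on the filling}

Let $\cC_0$ be the real vector space with basis $V$, and let $\cC_k = \wedge^{k+1} \cC_0$. A \emph{$k$-simplex} is a tuple $\sigma = (v_0, \dots, v_k) \in V^{k+1}$, which we also regard as the chain $v_0 \wedge \dots \wedge v_k$. We write $\sigma_i$ for the face that omits $v_i$, and $\partial\sigma = \sum_i (-1)^i \sigma_i$. The $\ell^1$-norm of a chain $c$ is denoted $\abs{c}_1$, and it satisfies $\abs{c \wedge c'}_1 \le \abs{c}_1 \abs{c'}_1$. If $a, b \in \cC_0$ have coefficient sum $1$ and $c \in \cC_k$ with $k \ge 1$, then
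\begin{equation}\label{eq:cone}
	\partial(a \wedge b) = b - a, \qquad \partial(a \wedge c) = c - a \wedge \partial c.
\end{equation}

Alternating functions $\omega \colon V^{k+1} \to \R$ are the same as linear functionals on $\cC_k$, and we put $d\omega = \omega \circ \partial$. Let $\cA^k_p$ be the Fr\'echet space of those $\omega$ for which
\[
	\norm{\omega}_R^p = \sum_{\diam \sigma \le R} \abs{\omega(\sigma)}^p
\]
is finite for every $R$, where diameters are measured in the graph metric. This is the alternating version of the asymptotic $\ell^p$-complex of Pansu and Elek; see \cite{Elek, BR-QI}. The next statement is standard, and we recall its proof briefly.

\begin{prop}\label{prop:coarse}
If a uniformly contractible complex $X$ of bounded geometry is quasi-isometric to $V$, then its complex of $\ell^p$-cochains is homotopy equivalent to $\cA^*_p$. Quasi-isometric fillings also have homotopy equivalent complexes $\cA^*_p$.
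\end{prop}
\begin{proof}
Choose mutually quasi-inverse maps between the two vertex sets. We extend them to chain maps, and construct homotopies from their compositions to the identities, by induction on the degree. Each step requires filling a cycle whose norm and diameter are bounded in terms of the diameter of the given simplex. In $\cC_*$, this is done by coning with \eqref{eq:cone}. In $X$, it is done by uniform contractibility, and the filling can be chosen with bounded norm because balls of a given radius have finitely many combinatorial types. By bounded geometry, the transposes of all these maps are continuous.
\end{proof}

\subsection{Other results}

We need a continuous version of the usual lemma on double complexes.

\begin{lemma}\label{lem:double}
Let $K^{i,j}$, where $i \ge 0$ and $j \ge -1$, be Fr\'echet spaces with commuting continuous differentials $d'$ and $d''$ of bidegrees $(1,0)$ and $(0,1)$. Suppose that there is a continuous map $s$ of bidegree $(0,-1)$ with $d''s + sd'' = \id$. Let $\Tot K$ be the total complex of the part $j \ge 0$, with differential $D = d' + (-1)^i d''$. Then $d'' \colon K^{*,-1} \to \Tot K$ is a homotopy equivalence.
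\end{lemma}
\begin{proof}
Up to signs, the mapping cone of this map is the total complex of all $K^{i,j}$, so it suffices to contract the latter. Put $t = (-1)^i s$. Then $Dt + tD = \id + N$, where $N$ has bidegree $(1,-1)$ and commutes with $D$. Each total degree contains finitely many bidegrees, so $N$ is nilpotent in each total degree. Thus, $t(\id + N)^{-1}$ is a continuous contraction.
\end{proof}

We also use a discrete Hardy inequality. If $m_n > 0$ satisfy $m_n \le C 2^{-\gamma(n'-n)} m_{n'}$ whenever $n \le n'$, then for all $g_n \ge 0$,
\begin{equation}\label{eq:hardy}
	\sum_n m_n \Bigl( \sum_{n' \ge n} g_{n'} \Bigr)^p \le C \sum_n m_n g_n^p.
\end{equation}
Indeed, $m_n^{1/p} \sum_{n' \ge n} g_{n'} \le C \sum_{n' \ge n} 2^{-\gamma(n'-n)/p} m_{n'}^{1/p} g_{n'}$, and Young's convolution inequality applies.

\section{Besov cochains and the filling}

Let $\mu_v$ be the restriction of $\mu$ to $B_v$, normalized to be a probability measure. For $F \in L^1(Z^{k+1})$, we define
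\[
	SF(v_0, \dots, v_k) = \int_{Z^{k+1}} F \, d\mu_{v_0} \cdots d\mu_{v_k}.
\]
Clearly $dS = Sd$. The goal of this section is to show that $S \colon B^*_p \to \cA^*_p$ is a homotopy equivalence.

\subsection{The double complex}

Let $\sigma = (v_0, \dots, v_i)$ be a simplex, let $z \in Z^{j+1}$, and let $R \ge 2$. We say that $(\sigma,z)$ is \emph{$R$-admissible} if
\[
	\diam \sigma \le R \quad \text{and} \quad \rho(z_l, x_{v_0}) \le R 2^{-\abs{v_0}} \text{ for } l = 0, \dots, j.
\]
For $i, j \ge 0$, let $K^{i,j}$ be the Fr\'echet space of measurable functions $\Phi(\sigma;z)$ on $V^{i+1} \times Z^{j+1}$ which are alternating in both groups of variables, and for which
\[
	\norm{\Phi}_R^p = \sum_{\sigma} \int_{\{z \,:\, (\sigma,z) \text{ is $R$-admissible}\}} \frac{\abs{\Phi(\sigma;z)}^p}{\mu(B_{v_0})^{j+1}} \, d\mu^{j+1}(z)
\]
is finite for every $R$. Taking $R$ large shows that $\Phi(\sigma;\cdot) \in L^p(Z^{j+1})$ for each $\sigma$. We extend $\Phi$ linearly to chains in the first variable.

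Suppose that $(\sigma,z)$ is $R$-admissible, and that $\tau$ is a simplex whose vertices are within distance $R$ of $v_0$. By \ref{F1}, the pair $(\tau,z)$ is $C(R)$-admissible, and its weight is comparable with that of $(\sigma,z)$. Moreover, each $\tau$ arises in this way from at most $C(R)$ simplices $\sigma$. This gives the following criterion.
\begin{enumerate}[label=(L)]
	\item\label{L} Let $T_z \colon \cC_i \to \cC_{i'}$ be linear maps that depend measurably and symmetrically on $z \in Z^{j+1}$. Suppose that, whenever $(\sigma,z)$ is $R$-admissible, $\abs{T_z\sigma}_1 \le C(R)$ and all vertices of $T_z\sigma$ are within distance $C(R)$ of $v_0$. Then the formula $\Phi(T_z\sigma; z)$ defines a continuous map $K^{i',j} \to K^{i,j}$.
\end{enumerate}

Let $d'$ and $d''$ be the differentials \eqref{eq:AS} in the variables $\sigma$ and $z$, respectively. They commute, and $d'$ is continuous by \ref{L}. Integrating out the omitted boundary point contributes a factor of at most $C(R)\mu(B_{v_0})$, so $d''$ is also continuous. We define
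\[
	\iota_V \omega(\sigma; z_0) = \omega(\sigma), \qquad \iota_Z F(v_0; z) = F(z).
\]
The map $\iota_V \colon \cA^i_p \to K^{i,0}$ is continuous, since $\mu$ is doubling.

To study $\iota_Z$, we attach to each $z \in Z^{j+1}$ the quantities
\[
	\lambda = \sup \{ n \ge 0 : 2^{-n} \ge \diam z \}, \qquad m_n = \mu(B(z_0, 2^{-n}))^{-(j+1)},
\]
and we put $n(v) = \min(\abs{v}, \lambda)$ for $v \in V$. Note that $\lambda = \infty$ if $j = 0$, and that $\lambda < \infty$ for a.e.\ $z$ if $j \ge 1$. By \eqref{eq:reverse}, the weights $m_n$ satisfy the hypothesis of \eqref{eq:hardy}.

\begin{lemma}\label{lem:weight}
Let $z \in Z^{j+1}$, let $0 \le l \le j$, and let $R \ge 2$.
\begin{enumerate}[label=(\roman*)]
	\item\label{it:w1} If $n \le \lambda$ and $v = \pi_n(z_l)$, then $(v,z)$ is $2$-admissible and $\mu(B_v)^{-(j+1)} \approx m_n$.
	\item\label{it:w2} If $(v,z)$ is $R$-admissible, then
	\[
		\dist(v, \pi_{n(v)}(z_l)) \le C(R) \quad \text{and} \quad \mu(B_v)^{-(j+1)} \approx_R m_{n(v)}.
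	\]
	In particular, $n(v)$ takes each value for at most $C(R)$ such vertices $v$.
	\item\label{it:w3} If $j \ge 1$, then $\norm{\iota_Z F}_R \approx_R \norm{F}_{B^j_p}$ for every alternating measurable $F$. Consequently, $d \colon B^j_p \to B^{j+1}_p$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
Part \ref{it:w1} follows from $\diam z \le 2^{-n}$ and doubling. In \ref{it:w2}, we have $\diam z \le 2R2^{-\abs{v}}$, and hence $0 \le \abs{v} - n(v) \le C(R)$. The claims then follow from \ref{F1}, \ref{F2}, and \ref{it:w1}.

For \ref{it:w3}, the first two parts and \eqref{eq:reverse} give
\[
	\sum_{v \,:\, (v,z) \text{ is $R$-admissible}} \frac{1}{\mu(B_v)^{j+1}} \approx_R \sum_{n \le \lambda} m_n \approx m_\lambda \approx \frac{1}{\mu(B(z_0, \diam z))^{j+1}}.
\]
Multiplying by $\abs{F(z)}^p$ and integrating proves the comparability. Since $\iota_Z d = d'' \iota_Z$ and $d''$ is continuous, $d$ is bounded.
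\end{proof}

\subsection{The two contractions}

The boundary variables can be contracted by averaging.

\begin{lemma}\label{lem:rows}
For every $i \ge 0$, the complex
\[
	0 \to \cA^i_p \xrightarrow{\iota_V} K^{i,0} \xrightarrow{d''} K^{i,1} \xrightarrow{d''} \cdots
\]
has a continuous contraction.
\end{lemma}
\begin{proof}
Let $\nu_\sigma = (i+1)^{-1} \sum_l \mu_{v_l}$, which is symmetric in the vertices of $\sigma$. For $\Phi \in K^{i,j}$, put
\[
	s''\Phi(\sigma; z_1, \dots, z_j) = \int_Z \Phi(\sigma; w, z_1, \dots, z_j) \, d\nu_\sigma(w).
\]
For $j = 0$, this is a function of $\sigma$ only. Since $\nu_\sigma$ is a probability measure, \eqref{eq:AS} shows that $s''$ is a contraction. If $\diam \sigma \le R$, then $\nu_\sigma$ is at most $C(R)\mu(B_{v_0})^{-1}$ times the restriction of $\mu$ to $B(x_{v_0}, C(R)2^{-\abs{v_0}})$. Hence, $s''$ is continuous by Jensen's inequality.
\end{proof}

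For the interior variables, the idea is as follows. The vertices that are admissible with a given $z$ stay close to a path from $o$ to level $\lambda$, and their weights grow geometrically along it. We contract towards the heavy end of the path. When $j = 0$, this end is at infinity, which is the reason for setting $B^0_p = 0$.

\begin{lemma}\label{lem:columns}
For every $j \ge 0$, the complex
\[
	0 \to B^j_p \xrightarrow{\iota_Z} K^{0,j} \xrightarrow{d'} K^{1,j} \xrightarrow{d'} \cdots
\]
has a continuous contraction.
\end{lemma}
\begin{proof}
Fix $z \in Z^{j+1}$, and let $c_n = (j+1)^{-1} \sum_l \pi_n(z_l) \in \cC_0$. For $v \in V$, define
\begin{equation}\label{eq:h0}
	h_z v = c_{n(v)} \wedge v + \sum_{n(v) \le n < \lambda} c_{n+1} \wedge c_n.
\end{equation}
If $j \ge 1$, then $\partial h_z v = v - c_\lambda$ by \eqref{eq:cone}. If $j = 0$, then \eqref{eq:h0} is a formal infinite sum. In both cases, $h_z v_1 - h_z v_0$ is a finite chain with boundary $v_1 - v_0$.

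For a simplex $\sigma$ of degree $i \ge 1$, let $b_\sigma = (i+1)^{-1} \sum_l v_l$, and define inductively
\[
	h_z \sigma = b_\sigma \wedge (\sigma - h_z \partial\sigma).
\]
This is alternating in $\sigma$ and symmetric in $z$. By induction, $\sigma - h_z\partial\sigma$ is a finite cycle, so \eqref{eq:cone} gives
\begin{equation}\label{eq:h}
	\partial h_z \sigma + h_z \partial\sigma = \sigma \qquad \text{for } i \ge 1.
\end{equation}
We put $s'\Phi(\sigma;z) = \Phi(h_z\sigma; z)$, and check that $s' \colon K^{i+1,j} \to K^{i,j}$ is continuous.

Suppose first that $i \ge 1$ and that $(\sigma,z)$ is $R$-admissible. If $i = 1$, then the sums in \eqref{eq:h0} for $v_0$ and $v_1$ cancel except for at most $R$ terms. By Lemma \ref{lem:weight}, the chain $h_z\partial\sigma$ thus has norm at most $C(R)$, and its vertices are within distance $C(R)$ of $v_0$. The same then holds for $h_z\sigma$, and by induction it holds for every $i \ge 1$. Hence, \ref{L} applies.

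Suppose next that $i = 0$. The first term of \eqref{eq:h0} is again covered by \ref{L}. For the second, let $g_n(z) = \abs{\Phi(c_{n+1} \wedge c_n; z)}$ for $n < \lambda$, and let $g_n(z) = 0$ otherwise. For $n < \lambda$, the vertices $\pi_{n+1}(z_l)$ and $\pi_n(z_{l'})$ are adjacent, since both of the corresponding balls contain $z_l$. Thus, Lemma \ref{lem:weight} \ref{it:w1} yields
\[
	\int_{Z^{j+1}} \sum_n m_n g_n^p \, d\mu^{j+1} \le C \norm{\Phi}_2^p.
\]
By Lemma \ref{lem:weight} \ref{it:w2} and \eqref{eq:hardy}, we have for a.e.\ $z$ that
\[
	\sum_{v \,:\, (v,z) \text{ is $R$-admissible}} \frac{1}{\mu(B_v)^{j+1}} \Bigl( \sum_{n \ge n(v)} g_n \Bigr)^p \le C(R) \sum_n m_n g_n^p.
\]
Integrating over $z$ proves continuity. This estimate also shows that, when $j = 0$, the series defining $s'\Phi$ converges absolutely for a.e.\ $z$.

By \eqref{eq:h}, we have $s'd' + d's' = \id$ on $K^{i,j}$ for $i \ge 1$. It remains to consider $\Phi \in K^{0,j}$, for which Lemma \ref{lem:weight} \ref{it:w1} gives
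\begin{equation}\label{eq:cn}
	\int_{Z^{j+1}} \sum_{n \le \lambda} m_n \abs{\Phi(c_n;z)}^p \, d\mu^{j+1} \le C \norm{\Phi}_2^p.
\end{equation}
If $j \ge 1$, put $e\Phi(z) = \Phi(c_\lambda; z)$. Then $e \colon K^{0,j} \to B^j_p$ is continuous by \eqref{eq:cn}, and we have $e \iota_Z = \id$ and $s'd' + \iota_Z e = \id$. If $j = 0$, then \eqref{eq:cn} implies that $\Phi(c_n;z) \to 0$ for a.e.\ $z$. Therefore,
\[
	s'd'\Phi(v;z) = \Phi(v;z) - \lim_{n \to \infty} \Phi(c_n;z) = \Phi(v;z),
\]
which is the required identity in this case.
\end{proof}

We can now compare the two complexes.

\begin{prop}\label{prop:S}
The map $S \colon B^*_p \to \cA^*_p$ is a homotopy equivalence.
\end{prop}
\begin{proof}
We apply Lemma \ref{lem:double} twice, the second time with the two indices exchanged. By Lemmas \ref{lem:rows} and \ref{lem:columns}, both $\iota_V \colon \cA^*_p \to \Tot K$ and $\iota_Z \colon B^*_p \to \Tot K$ are homotopy equivalences.

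For $\Phi \in K^{i,j}$ and $k = i + j$, define
\[
	\Pi_0\Phi(v_0, \dots, v_k) = \int_{Z^{j+1}} \Phi(v_0, \dots, v_i; z) \, d\mu_{v_i}(z_0) \cdots d\mu_{v_k}(z_j).
\]
Let $\Pi\Phi = \Alt \Pi_0\Phi$, where $\Alt$ is the signed average over all permutations of $v_0, \dots, v_k$. By Jensen's inequality and \ref{F1}, the map $\Pi \colon \Tot K \to \cA^*_p$ is continuous.

We claim that $\Pi$ is a chain map. Since $\Alt$ commutes with $d$, it suffices to check that $\Pi_0 D = d\Pi_0$. At a given simplex, this identity involves finitely many of the functions $\Phi(\sigma;\cdot)$, so we may assume that $\Phi(\sigma;z) = \alpha(\sigma)\beta(z)$. In this case, $\Pi_0\Phi$ is the cup product $\alpha \cup S\beta$, and the identity is the Leibniz rule.

Finally, $\Pi\iota_V = \id$ and $\Pi\iota_Z = S$. The first equality shows that $\Pi$ is a homotopy equivalence, and the second then proves the claim.
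\end{proof}

Theorem \ref{thm:main} follows by combining Propositions \ref{prop:filling}, \ref{prop:coarse}, and \ref{prop:S}. Since $\cA^*_p$ is defined without reference to $\mu$, the same propositions give the invariance statements made after the theorem.

\section{Lipschitz cochains}

In this section, $Z$ is Ahlfors $Q$-regular, and we prove Theorem \ref{thm:ranges} in the complex $\cA^*_p$. Regularity is used through the bound
\begin{equation}\label{eq:count}
	\#\{ v \in V_m : \pi_n(x_v) = w \} \le C(R) 2^{Q(m-n)} \qquad \text{for } w \in V_n, \ n \le m + R.
\end{equation}
We denote by $\norm{\omega}_{R,m}^p$ the part of the sum $\norm{\omega}_R^p$ that comes from simplices with $\abs{v_0} = m$.

\subsection{Retractions to a finite level}

Normalizing the functions $z \mapsto \max(2 - 2^n\rho(z,x_w), 0)$ gives a partition of unity $(\phi_w)_{w \in V_n}$ on $Z$, where $\phi_w$ is $C2^n$-Lipschitz and vanishes outside $B_w$. We define linear maps $f_n \colon \cC_0 \to \cC_0$ by
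\[
	f_n v = \begin{cases} v & \text{if } \abs{v} \le n, \\ \sum_{w \in V_n} \phi_w(x_v) \, w & \text{if } \abs{v} > n. \end{cases}
\]
They preserve coefficient sums, so their exterior powers are chain maps on $\cC_*$, which we also denote by $f_n$. Note that $f_0 v = o$ for all $v$, so $f_0$ vanishes in positive degrees.

Let $P_n \colon \cC_j \to \cC_{j+1}$ be the prism operator, obtained by antisymmetrizing
\begin{equation}\label{eq:prism}
	\sum_{i=0}^j (-1)^i f_n v_0 \wedge \dots \wedge f_n v_i \wedge f_{n+1} v_i \wedge \dots \wedge f_{n+1} v_j
\end{equation}
in $v_0, \dots, v_j$. It satisfies $\partial P_n + P_n \partial = f_{n+1} - f_n$. The point of using alternating chains is that these operators contract a $j$-simplex in $j$ directions at once.

\begin{lemma}\label{lem:contract}
Let $\sigma = (v_0, \dots, v_j)$, where $\diam \sigma \le R$ and $\abs{v_0} = m$. If $n \ge m + R$, then $f_n\sigma = \sigma$ and $P_n\sigma = 0$. If $n < m + R$, then all vertices of $f_n\sigma$ and $P_n\sigma$ are within distance $C(R)$ of $\pi_n(x_{v_0})$, and
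\[
	\abs{f_n\sigma}_1 + \abs{P_n\sigma}_1 \le C(R) 2^{-j(m-n)}.
\]
\end{lemma}
\begin{proof}
If $n \ge m + R$, then $f_n v_i = f_{n+1} v_i = v_i$ for all $i$, and every term of \eqref{eq:prism} has a repeated factor.

Suppose that $n < m + R$. A vertex $w$ of $f_n v_i$ or $f_{n+1} v_i$ satisfies $n - 2R \le \abs{w} \le n + 1$ and $x_{v_i} \in B_w$. The claim on the location of the vertices thus follows from \ref{F1} and \ref{F2}.

All factors in \eqref{eq:prism} have norm $1$, which proves the estimate if $m \le n + R + 1$. Otherwise, $\abs{v_i} > n + 1$ for all $i$, and the Lipschitz bound on the partitions of unity gives
\[
	\abs{f_n v_i - f_n v_l}_1 + \abs{f_{n+1} v_i - f_{n+1} v_l}_1 \le C(R) 2^{n-m}.
\]
In each term of \eqref{eq:prism}, subtract $f_n v_0$ from the other factors $f_n v_l$, and $f_{n+1} v_j$ from the other factors $f_{n+1} v_l$. The term is unchanged, and $j$ of its factors now have norm at most $C(R)2^{n-m}$. The same argument applies to $f_n\sigma$.
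\end{proof}

\begin{lemma}\label{lem:levels}
Let $k \ge 1$, $\omega \in \cA^k_p$, and $R \ge 1$. There is a non-negative sequence $(a_n) \in \ell^p$ such that, whenever $n < m + R$,
\begin{align*}
	\norm{\omega \circ f_n}_{R,m} &\le 2^{(Q/p - k)(m-n)} a_n, \\
	\norm{\omega \circ P_n}_{R,m} &\le 2^{(Q/p - k + 1)(m-n)} a_n.
\end{align*}
\end{lemma}
\begin{proof}
For $w \in V$, let $\omega^*(w)$ be the maximum of $\abs{\omega}$ over the $k$-simplices whose vertices are within distance $C(R)$ of $w$, with $C(R)$ as in Lemma \ref{lem:contract}. Then $\omega^* \in \ell^p(V)$. We apply Lemma \ref{lem:contract} with $j = k$ for $f_n$ and with $j = k - 1$ for $P_n$, and sum over simplices using \eqref{eq:count}. This gives the claim with $a_n$ a constant multiple of $\norm{\omega^*}_{\ell^p(V_n)}$.
\end{proof}

\subsection{Vanishing}

For a function $g \colon V \to \R$, let $\bar g(\sigma)$ be its average over the vertices of $\sigma$. For an alternating function $\alpha$, we put $L_g\alpha = d(\bar g\alpha) - \bar g \, d\alpha$. Then
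\begin{equation}\label{eq:L}
	L_g\alpha(\sigma) = \sum_i (-1)^i \bigl( \bar g(\sigma_i) - \bar g(\sigma) \bigr) \alpha(\sigma_i) \quad \text{and} \quad dL_g = -L_g d.
\end{equation}

\begin{prop}\label{prop:vanish}
Let $k \ge 2$, and let $\omega \in \cA^k_p$ be a cocycle. If $p > Q/(k-1)$, then $\omega \in d\cA^{k-1}_p$. If $p = Q/(k-1) > 1$, then $\omega$ is in the closure of $d\cA^{k-1}_p$.
\end{prop}
\begin{proof}
Let $\eta = \sum_{n \ge 0} \omega \circ P_n$, which is a finite sum at each simplex. Since $d\omega = 0$, we have
\[
	d\eta = \sum_{n \ge 0} \omega \circ (f_{n+1} - f_n) = \omega - \omega \circ f_0 = \omega.
\]
For each $R$, Lemma \ref{lem:levels} gives
\begin{equation}\label{eq:eta}
	\norm{\eta}_{R,m} \le \sum_{n < m + R} 2^{(Q/p - k + 1)(m-n)} a_n.
\end{equation}
If $p > Q/(k-1)$, then the right hand side is $p$-summable in $m$ by Young's inequality, so $\eta \in \cA^{k-1}_p$.

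Suppose that $p = Q/(k-1) > 1$. By \eqref{eq:eta}, H\"older's inequality, and the fact that the tails of $(a_n)$ tend to zero in $\ell^p$, we have $\norm{\eta}_{R,m} = o(m^{1 - 1/p})$ as $m \to \infty$. Let $\chi_N(v) = \min(1, \max(2 - \abs{v}/N, 0))$. Then $\bar\chi_N\eta \in \cA^{k-1}_p$, and
\[
	d(\bar\chi_N\eta) = \bar\chi_N\omega + L_{\chi_N}\eta.
\]
The first term converges to $\omega$ as $N \to \infty$. For the second, \eqref{eq:L} yields
\[
	\norm{L_{\chi_N}\eta}_R^p \le \frac{C(R)}{N^p} \sum_{m \le 2N + 2R} \norm{\eta}_{R,m}^p \xrightarrow[N \to \infty]{} 0. \qedhere
\]
\end{proof}

\subsection{Density and non-vanishing}

For functions $g_1, \dots, g_k$, the number $[g_1, \dots, g_k](y_0, \dots, y_k)$ is $k!$ times the integral of $dt_1 \wedge \dots \wedge dt_k$ over the affine simplex in $\R^k$ with vertices $(g_1(y_b), \dots, g_k(y_b))$. Applying Stokes' theorem to $t_1 \, dt_2 \wedge \dots \wedge dt_k$, we obtain
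\begin{equation}\label{eq:stokes}
	[g_1, \dots, g_k] = k \, d\bigl( \bar g_1 [g_2, \dots, g_k] \bigr) = k \, L_{g_1} [g_2, \dots, g_k],
\end{equation}
where the empty bracket is the constant $1$. The same number is also the determinant of the matrix with columns $(1, g_1(y_b), \dots, g_k(y_b))$, for $b = 0, \dots, k$. By multilinearity in the columns, we have for Lipschitz functions $u_a \colon Z \to \R$ that
\begin{equation}\label{eq:Sdet}
	S[u_1, \dots, u_k] = [Su_1, \dots, Su_k].
\end{equation}

We call $g \colon V \to \R$ an \emph{extension} of a Lipschitz function $u \colon Z \to \R$ if $g(v) - u(x_v) = O(2^{-\abs{v}})$. For example, $Su$ is an extension of $u$. An extension oscillates by $O(2^{-\abs{v_0}})$ on simplices of bounded diameter. Since $\# V_m \le C2^{Qm}$, the bracket of $k$ extensions is in $\cA^k_p$ when $p > Q/k$.

\begin{prop}\label{prop:dense}
Let $k \ge 1$ and $p > Q/k$. Then the classes of the cocycles $S[u_1, \dots, u_k]$, with $u_a \colon Z \to \R$ Lipschitz, span a dense subspace of $\overline{H}{}^k(\cA^*_p)$.
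\end{prop}
\begin{proof}
Let $\omega \in \cA^k_p$ be a cocycle. By Lemmas \ref{lem:contract} and \ref{lem:levels},
\[
	\norm{\omega - \omega \circ f_n}_R^p \le C \sum_{m > n - R} \bigl( \norm{\omega}_{R,m}^p + 2^{(Q - kp)(m-n)} a_n^p \bigr) \xrightarrow[n \to \infty]{} 0.
\]
It thus suffices to consider the cocycle $\omega \circ f_n$ for a fixed $n$.

The range of $f_n$ consists of chains on the finite set $W = V_0 \cup \dots \cup V_n$. By \eqref{eq:cone}, the restriction of $\omega$ to $W$ is the differential of an alternating function on $W^k$. Such a function is a linear combination of determinants formed from $k$ of the indicator functions $1_w$, with $w \in W$. Expanding along the row of ones, we see that the restriction of $\omega$ is a linear combination of the brackets $[1_{w_1}, \dots, 1_{w_k}]$. Hence, $\omega \circ f_n$ is a linear combination of the brackets $[g_{w_1}, \dots, g_{w_k}]$, where $g_w(v)$ is the coefficient of $w$ in $f_n v$. The function $g_w$ is an extension of $\phi_w$ if $\abs{w} = n$, and an extension of $0$ otherwise.

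By \eqref{eq:Sdet}, it remains to show that the class of a bracket does not depend on the choice of extensions. We change one extension at a time, and may assume that it is the first. The difference $e$ of two extensions of the same function is $O(2^{-\abs{v}})$. Thus, $\bar e [g_2, \dots, g_k]$ is $O(2^{-k\abs{v_0}})$ on simplices of bounded diameter, and so belongs to $\cA^{k-1}_p$. By \eqref{eq:stokes}, it follows that $[e, g_2, \dots, g_k] \in d\cA^{k-1}_p$.
\end{proof}

\begin{prop}\label{prop:nonvanish}
Let $1 \le k < n$, $1 \le r \le p$, $p > Q/k$, and $1/r - 1/p < (n-k)/Q$. If $\overline{H}{}^n(\cA^*_r) \ne 0$, then $\overline{H}{}^k(\cA^*_p) \ne 0$.
\end{prop}
\begin{proof}
The assumptions imply that $r > Q/n$. By Proposition \ref{prop:dense}, there are extensions $g_1, \dots, g_n$ of Lipschitz functions such that $[g_1, \dots, g_n]$ is non-zero in $\overline{H}{}^n(\cA^*_r)$.

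The function $v \mapsto 2^{-\abs{v}}$ is in $\ell^q(V)$ for every $q > Q$. By \eqref{eq:L} and H\"older's inequality, $L_{g_a} \colon \cA^i_s \to \cA^{i+1}_t$ is therefore continuous whenever $s, t \ge 1$ and $0 \le 1/t - 1/s < 1/Q$. Dividing the interval $[1/p, 1/r]$ into $n - k$ equal parts, we obtain a continuous map
\[
	L = L_{g_1} \cdots L_{g_{n-k}} \colon \cA^i_p \to \cA^{i+n-k}_r,
\]
which commutes with $d$ up to sign. In particular, $L$ preserves the closure of the coboundaries. By \eqref{eq:stokes}, it maps the cocycle $[g_{n-k+1}, \dots, g_n] \in \cA^k_p$ to a non-zero multiple of $[g_1, \dots, g_n]$. This cocycle is thus non-zero in $\overline{H}{}^k(\cA^*_p)$.
\end{proof}

In view of Propositions \ref{prop:filling}, \ref{prop:coarse}, and \ref{prop:S}, the three parts of Theorem \ref{thm:ranges} are Propositions \ref{prop:vanish}, \ref{prop:dense}, and \ref{prop:nonvanish}.

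\section{Groups and manifolds}

We use two groups of standard facts. First, if $\Gamma$ acts properly and cocompactly on a contractible simplicial complex $X$, then $b_k^{(2)}(\Gamma)$ is zero exactly when $\red{2}{k}(X)$ is. For a closed $n$-manifold $M$, we have
\begin{equation}\label{eq:atiyah}
	b_k^{(2)}(\widetilde M) = b_{n-k}^{(2)}(\widetilde M) \quad \text{and} \quad \chi(M) = \sum_{k=0}^n (-1)^k b_k^{(2)}(\widetilde M);
\end{equation}
see \cite[Chapters 1 and 6]{Luck}.

Second, suppose that a non-elementary group $\Gamma$ acts convex cocompactly on a proper $\mathrm{CAT}(-1)$ space with critical exponent $\delta$. Then $\Gamma$ is hyperbolic, and the visual metric of parameter $e$ on the limit set is an Ahlfors $\delta$-regular metric in the conformal gauge of $\partial\Gamma$; see \cite{Bourdon-CAT, Coornaert}.

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Suppose that the gauge contains an Ahlfors $Q$-regular metric with $Q \le 2k-2$. Theorem \ref{thm:ranges} \ref{it:vanish}, applied to a Rips complex with $p = 2$, gives $b_k^{(2)}(\Gamma) = 0$. This proves the first claim.

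For the second, we normalize the maximal sectional curvature to be $-1$. The critical exponent is at most the volume entropy of the ambient space. This is $N - 1$ in the real case, and $N$ in the complex case, where $N$ is even. In both cases, $k > N/2$ implies that $k \ge 2$ and $\delta \le 2k-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifolds}]
The universal cover $X = \widetilde M$ is a hyperbolic complex. Orient its $n$-simplices coherently. Summation over them is a continuous functional on the $\ell^1$-cochains of degree $n$. It vanishes on coboundaries, since every $(n-1)$-simplex is a face of two $n$-simplices with opposite induced orientations. It does not vanish on the indicator of a single $n$-simplex, which is a cocycle. Hence, $\red{1}{n}(X) \ne 0$.

The inequalities in \ref{it:M1} are strict, so they still hold with $Q$ replaced by the dimension $Q'$ of a suitable Ahlfors regular metric in the gauge. They then state that $p > Q'/k$ and $1 - 1/p < (n-k)/Q'$. Part \ref{it:M1} thus follows from Theorem \ref{thm:ranges} \ref{it:nonvanish} with $r = 1$.

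In both \ref{it:M2} and \ref{it:M3}, the gauge contains an Ahlfors regular metric of dimension at most $2m$. By Theorem \ref{thm:ranges} \ref{it:vanish}, we have $b_k^{(2)}(\widetilde M) = 0$ for $k \ge m + 1$. By \eqref{eq:atiyah}, the same holds for $k \le m - 1$, and $(-1)^m\chi(M) = b_m^{(2)}(\widetilde M)$. Finally, if $Q < 2m$, then $Q - m < Q/2 < m$. Part \ref{it:M1} with $k = m$ and $p = 2$ then gives $b_m^{(2)}(\widetilde M) > 0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
In the first case, the critical exponent of the action on $\widetilde M$ equals the volume entropy. In the second case, the action on $\Hyp^{n+1}$ is not cocompact, since $\pi_1(M)$ has cohomological dimension $n$. Its critical exponent is therefore less than $n$, by Sullivan \cite{Sullivan}. In both cases, $\Cdim \partial\pi_1(M) < n$, and Theorem \ref{thm:manifolds} \ref{it:M2} applies.
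\end{proof}

\end{document}
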